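# Generic chains in dependent theories: a proof of Shelah's unique limit model conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a dependent (NIP) theory and $\lambda=\lambda^{<\lambda}>|T|$. We prove that for each $\gamma<\lambda$ there is, up to isomorphism, exactly one generic chain of length $\gamma$ of models of $T$ of size $\lambda$. This proves Shelah's unique limit model conjecture. It also proves the generic pair conjecture for all such $\lambda$, removing the hypothesis $\lambda>\beth_\omega$.

## 1. Introduction

Let $T$ be a complete theory with infinite models, and suppose $\lambda=\lambda^{<\lambda}>|T|$ and $2^\lambda=\lambda^+$. Write the saturated model of size $\lambda^+$ as the union of a continuous elementary chain $(M_\alpha)_{\alpha<\lambda^+}$ of models of size $\lambda$. For regular $\kappa<\lambda$, let $\mathbf n_{\lambda,\kappa}(T)$ be the minimum, over clubs $E\subseteq\lambda^+$, of the number of isomorphism types of $M_\delta$ with $\delta\in E$ and $\operatorname{cf}\delta=\kappa$. Shelah made two conjectures.

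* **Unique limit model conjecture.** If $T$ is dependent, then $\mathbf n_{\lambda,\kappa}(T)=1$. See [Sh950, Conjecture 1.59], and also [Sh877, Conjecture 0.1] and [Sh906, Remark 0.8(2)].
* **Generic pair conjecture.** $T$ is dependent if and only if it has the *generic pair property*: on some club, all pairs $(M_\beta,M_\alpha)$ with $\alpha<\beta$ of cofinality $\lambda$ are isomorphic. See [Sh877, Conjecture 0.2].

**Previous results.** For independent $T$, Shelah proved that $\mathbf n_{\lambda,\kappa}(T)=2^\lambda$ and that the generic pair property fails [Sh877], [Sh906, Theorems 2.8 and 2.9]. For dependent $T$, he proved the generic pair property for measurable $\lambda$ [Sh900], and then for $\lambda>|T|+\beth_\omega$ [Sh950]. Existence results for limit models were known for stable theories [Sh868] and for dense linear orders [Sh877, Theorem 1.1]. To my knowledge, the limit model conjecture for general dependent theories was open for every $\lambda$, even measurable $\lambda$.

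**New results.** The main theorem needs no assumption on $2^\lambda$. Let $\mathbb M\models T$ be $\lambda^+$-saturated and let $\Omega$ be a sufficiently large regular cardinal. A *standard chain* of length $\gamma<\lambda$ is a chain $(\mathbb M\cap H_i)_{i<\gamma}$ such that:

* $H_i\prec(H(\Omega),\in)$, $|H_i|=\lambda$, and $\lambda\cup\{\lambda,\mathbb M\}\subseteq H_i$;
* $H_i$ is closed under sequences of length $<\lambda$;
* $H_i\in H_j$ for $i<j$.

An elementary chain $(M_i)_{i<\gamma}$ is *generic* if each initial segment $(M_i)_{i\le k}$, $k<\gamma$, is isomorphic to a standard chain. An isomorphism of chains is an isomorphism of their unions that maps each term onto the corresponding term.

**Theorem A.** *Let $T$ be dependent and $\lambda=\lambda^{<\lambda}>|T|$. Any two generic chains of the same length $\gamma<\lambda$ are isomorphic.*

**Theorem B.** *Assume $\lambda=\lambda^{<\lambda}>|T|$ and $2^\lambda=\lambda^+$. If $T$ is dependent, there is a club $E\subseteq\lambda^+$ such that, for $\delta_0<\dots<\delta_n$ in $E$, the isomorphism type of the chain $(M_{\delta_0},\dots,M_{\delta_n})$ depends only on $(\operatorname{cf}\delta_0,\dots,\operatorname{cf}\delta_n)$. Hence, for every complete $T$ with $|T|<\lambda$ and every regular $\kappa<\lambda$, the following are equivalent:*

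1. *$T$ is dependent;*
2. *$\mathbf n_{\lambda,\kappa}(T)=1$;*
3. *$\mathbf n_{\lambda,\kappa}(T)<2^\lambda$;*
4. *$T$ has the generic pair property at $\lambda$.*

Thus both conjectures hold in full.

**Theorem C.** *Let $T$ be dependent and $\lambda=\lambda^{<\lambda}>|T|$.*

1. *For every regular $\kappa<\lambda$, $T$ has an invariantly medium $(\lambda,\kappa)$-limit model, as conjectured in [Sh877]. (The definition is recalled in §8.)*
2. *Over the saturated model of size $\lambda$ there are, up to automorphism, at most $\lambda$ types in any fixed set of fewer than $\lambda$ variables.*

For $\lambda>|T|+\beth_\omega$, part (2) is due to Shelah [Sh950], who gives finer bounds.

**Method.** The model $M_{i+1}$ realizes only $\lambda$ types over $M_i$, and later models may realize new ones. We build the isomorphism one level at a time, requiring it to match the types realized at every later level. To extend such a map from $N$ to $M$, we classify externally definable relations on $M$ up to $\operatorname{Aut}(M/N)$, where $N$ may have the same size as $M$. This occupies §§3–5. The extension argument is in §§6–7.

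Several ideas have precedents. Lemma 3.1 is a finite form of Shelah's decomposition argument [Sh900]. The splitting argument in Theorem 3.3 is related to his partition theorems [Sh950, §4], and its conclusion is related to the main result of [BBKS]. Matching realized types level by level follows his proof for linear orders. The independence notion in §5 is inspired by Krupiński's independence in Polish structures [Kr].

## 2. Conventions and quoted facts

Until §8, $T$ is dependent and $\lambda=\lambda^{<\lambda}>|T|$. So $\lambda$ is regular and uncountable. *Small* means of size $<\lambda$. Tuples are finite unless stated otherwise.

A *relation* on $M$ is a subset of a specified $M^n$, $n\ge1$. *Definable* means definable with parameters from $M$. A relation is *external* if it has the form $\varphi(M,d)$ with $d$ in the monster model. For an ultrafilter $\mathcal D$, put
$$\lim_{t\to\mathcal D}R_t=\{z: z\in R_t\text{ for $\mathcal D$-most }t\}.$$
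If the $R_t$ are externally defined by instances of one formula, their limit is external, by compactness.

A relation $E$ is *$\theta$-honest* if every finite subset of $E$ is contained in some $\theta(M,w)\subseteq E$ with $w$ from $M$.

The proof of Theorem A uses three known results.

**Fact 2.1** (Chernikov–Simon [CS, Theorem 11]). *For every $\varphi$ there is $\theta$ such that, in every model $M$, every set $\varphi(M,d)$ is $\theta$-honest.*

**Fact 2.2** (Shelah [Sh783]). *The external relations on a model are closed under first-order definability.*

**Fact 2.3** (Simon [Si, Theorem 3.30 and the accompanying remark]). *Let $I_1+I_2+I_3$ be indiscernible, with $I_1,I_3$ infinite and $I_1+I_3$ indiscernible over $z$. If $\theta(z,a)$ holds for the terms $a$ of $I_1+I_3$, then it holds for all but finitely many terms of $I_2$.*

We also use the following pigeonhole principle.

**(P)** Suppose each small subset of a set has a witness from a fixed small list, and a witness for a subset also works for its subsets. Then one witness works for all small subsets.

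Indeed, otherwise take the union of one counterexample for each witness.

## 3. External relations on a saturated model

**Lemma 3.1.** *Let $N$ be any model, let $U=\varphi(N,d)\subseteq N^z$, and let $\mathcal R$ be a set of ultrafilters on $N^z$ containing $U$. There are $r_0,\dots,r_{k-1}\in\mathcal R$ and a formula $\psi$ such that the external relation*
$$S(z,p)\iff\lim_{z_{k-1}\to r_{k-1}}\cdots\lim_{z_0\to r_0}\psi(z,p,z_0,\dots,z_{k-1})$$
*has this property: for every $r\in\mathcal R$ there is $p$ from $N$ with $S(N,p)\in r$ and $S(N,p)\subseteq U$.*

*Proof.* Choose $n$ larger than the VC-dimension of $\varphi$. For $\eta\in2^n$ let
$$P_\eta(z_0,\dots,z_{n-1})=\exists x\bigwedge_{i<n}\varphi(z_i,x)^{\eta(i)},$$
where exponent $0$ denotes negation or complement. Given $r_0,\dots,r_{k-1}$ with $k\le n$, let $P^k_\eta(z_k,\dots,z_{n-1})$ be the iterated limit of $P_\eta$ as in the statement. Call the sequence *free* if, for all $\eta$, $P^k_\eta$ holds whenever $z_i\in U^{\eta(i)}$ for all $i\ge k$.

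The empty sequence is free, as witnessed by $d$. A free sequence of length $n$ would give one tuple satisfying all the $P_\eta$, which is impossible. So there is a free sequence from $\mathcal R$, of length $k<n$, with no free extension by a member of $\mathcal R$.

Let $r\in\mathcal R$. Since appending $r$ destroys freeness, there are $\eta$ and $p=(z_{k+1},\dots,z_{n-1})$, with $z_i\in U^{\eta(i)}$, such that $\{z:\neg P^k_\eta(z,p)\}\in r$. By freeness this set is disjoint from $U^{\eta(k)}$. Since $U\in r$, we have $\eta(k)=0$, and the set is contained in $U$.

Finally, code the finitely many formulas $\neg P_\eta$ by one formula $\psi$, using equalities between extra parameters. ∎

For the rest of this section, $M$ is saturated of size $\lambda$. Write
$$V\Subset U$$
if every small subset of $V$ is contained in a definable subset of $U$. This relation is preserved by automorphisms. If $V\Subset U$ and $V'\Subset U'$, then $V\cap V'\Subset U\cap U'$.

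**Lemma 3.2.** *Let $\Theta=\lim_{b\to\mathcal D}\theta(M,b)$, where $\mathcal D$ is an ultrafilter on a small set $B$ of tuples from $M$. There are a small set $B'$, an ultrafilter $\mathcal D'$ on $B'$, and sets $V_b\Subset\Theta$ for $b\in B'$, externally defined by instances of one formula, such that each $z\in\Theta$ lies in $V_b$ for $\mathcal D'$-most $b$.*

*Proof.* By Fact 2.3 and compactness, there are $n$ and formulas $\iota(\bar x_1,\bar x_2,\bar x_3)$ and $\chi(z,\bar x_1,\bar x_3)$, with each $\bar x_i$ a sequence of $n$ tuples, such that:

* $\iota$ says that $\bar x_1\bar x_2\bar x_3$ is indiscernible for a certain finite set of formulas;
* $\chi$ says that $\bar x_1\bar x_3$ is indiscernible over $z$ for a certain finite set of formulas, and that all its terms satisfy $\theta(z,\cdot)$;
* $\iota\wedge\chi$ implies that some term of $\bar x_2$ satisfies $\theta(z,\cdot)$.

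Let $q$ be the global average type of $\mathcal D$, and let $q_n$ be the global type of its Morley sequence of length $n$. Then $q_n$ is $B$-invariant and is the average of a product ultrafilter $\mathcal D'$ on $B^n$. Take $\bar c\models q_n|M$ and $\bar a\models q_n|M\bar c$. Put
$$B'=\{\bar b\in B^n:\iota(\bar c,\bar a,\bar b)\},\qquad V_{\bar b}=\chi(M,\bar c,\bar b).$$
Morley sequences of $q$ over $M$ are $M$-indiscernible. Hence $B'\in\mathcal D'$, and each $z\in\Theta$ lies in $\mathcal D'$-most $V_{\bar b}$.

Let $\bar b\in B'$ and let $Z\subseteq V_{\bar b}$ be small. Choose $\bar c'$ in $M$ with $\bar c'\equiv_{BZ}\bar c$. The definable set $\chi(M,\bar c',\bar b)$ contains $Z$. By invariance $\bar c'\bar a\equiv_B\bar c\bar a$, so $\iota(\bar c',\bar a,\bar b)$ holds. Thus every $z\in\chi(M,\bar c',\bar b)$ satisfies $\theta(z,a)$ for some term $a$ of $\bar a$. Since $a\models q|M$, this means $z\in\Theta$. ∎

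A family of definable sets is *bounded in $U$* if the union of each small subfamily is contained in a definable subset of $U$.

**Theorem 3.3.** *Let $U$ be an external relation on $M$.*

(a) *$U$ is the union of a small family of sets $X\Subset U$.*

(b) *If $(E_\alpha)_{\alpha<\lambda}$ is bounded in $U$, there is a sequence $(D_\beta)_{\beta<\lambda}$, bounded in $U$ and defined by instances of one formula, with $E_\alpha\subseteq D_\beta$ for $\alpha<\beta$.*

(c) *The sets in (a) can be chosen external.*

*Proof.* (a) Apply Lemma 3.1 to the ultrafilters that contain a small subset of $U$. The resulting $S$ is a limit along an ultrafilter on a small set. If $Z\subseteq U$ is small, compactness of the space of ultrafilters on $Z$ shows that finitely many sets $S(M,p)\subseteq U$ cover $Z$. By (P), a fixed number suffices. Taking their disjunction, we obtain a relation $\Theta(z,u)$ as in Lemma 3.2 and tuples $u_Z$ such that
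$$Z\subseteq\Theta(M,u_Z)\subseteq U\qquad\text{for all small }Z\subseteq U.$$
Let $B'$, $\mathcal D'$ and $V_b$ be given by that lemma.

Order $I=[U]^{<\lambda}$ by inclusion. A small union of non-cofinal subsets of $I$ is non-cofinal. For $b\in B'$ and cofinal $Y\subseteq I$, put
$$X(b,Y)=\bigl\{z\in U:\{Z\in Y:(z,u_Z)\notin V_b\}\text{ is not cofinal}\bigr\}.$$
Then $X(b,Y)\Subset U$. Indeed, for small $X_0\subseteq X(b,Y)$ there is $Z\in Y$ with $X_0\times\{u_Z\}\subseteq V_b$. Some definable subset of $\Theta$ contains $X_0\times\{u_Z\}$, and its fibre at $u_Z$ lies between $X_0$ and $U$.

Suppose (a) fails, and let $Y_1,\dots,Y_m$ be cofinal. Choose $z\in U$ outside all the sets $X(b,Y_i)$. For all $b$ and $i$, the set $\{Z\in Y_i:(z,u_Z)\notin V_b\}$ is then cofinal.

Its complement in $Y_i$ is cofinal for $\mathcal D'$-most $b$. Otherwise we could choose $Z\in Y_i$ containing $z$ and lying outside all the non-cofinal complements. Then $(z,u_Z)\in\Theta$ would lie outside $\mathcal D'$-most $V_b$, contrary to Lemma 3.2.

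So a single pair $(z,b)$ splits each $Y_i$ into two cofinal sets. Start with $I$ and repeat $n$ times. We obtain $(z_1,b_1),\dots,(z_n,b_n)$ such that the conditions $(z_i,u)\in V_{b_i}$ on $u$ are independent. For large $n$ this contradicts NIP.

(b) Choose definable $D_\beta$ with $\bigcup_{\alpha<\beta}E_\alpha\subseteq D_\beta\subseteq U$. These inclusions survive passing to a cofinal subsequence and reindexing. So we may assume $D_\beta=\theta(M,w_\beta)$ for one $\theta$.

The set $Q=\{w:\theta(M,w)\subseteq U\}$ is external by Fact 2.2. By (a), we may also assume $\{w_\beta:\beta<\lambda\}\Subset Q$. For definable $Q_0\subseteq Q$, the union $\bigcup_{w\in Q_0}\theta(M,w)$ is a definable subset of $U$. Hence $(D_\beta)$ is bounded in $U$.

(c) Let $X=\{z_\alpha:\alpha<\lambda\}\Subset U$, allowing repetitions. Apply (b) to the singletons $\{z_\alpha\}$, and let $V$ be the limit of the $D_\beta$ along a uniform ultrafilter on $\lambda$. Then $V$ is external and $X\subseteq V\subseteq\bigcup_\beta D_\beta$. So $V\Subset U$. ∎

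## 4. Working over a submodel

In §§4–6, fix $N\prec M$ with $|M|=\lambda$, and assume:

**(S)** $M$ realizes every finitely satisfiable set of formulas that consists of a small set of formulas over $M$ together with a small number of types $\operatorname{tp}(a/N)$ of tuples $a$ from $M$. These types may be written in any variables.

In particular, $M$ is saturated. Put $G=\operatorname{Aut}(M/N)$. By (S) and back-and-forth, every small partial map of $M$ that is elementary over $N$ extends to an element of $G$. So the $G$-orbits on tuples are the sets of realizations of types over $N$.

For a relation $U$, put
$$[U]=\bigcup_{g\in G}gU.$$
This records which types over $N$ are realized in $U$. For $A\subseteq M$, let $G_A$ be its pointwise stabilizer. For a family $\mathcal L$ of relations, let $G_{\mathcal L}$ be the subgroup preserving each member of $\mathcal L$.

The first lemma describes $[U]$ by external relations on the smaller model.

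**Lemma 4.1 (coding).** *Let $U\subseteq M^z$ be external. There is a small family of external relations $R_{t,\chi}(m,p)$ and $P_{t,\chi}(p)$ on $N$, indexed by $t$ in a small set and by all formulas $\chi(z,m)$, such that for $z\in M^z$,*
$$z\in[U]\iff\exists t\ \forall\chi\ \exists p\in P_{t,\chi}\ \bigl(\chi(z,N)\subseteq R_{t,\chi}(N,p)\bigr).$$

We call such a family a *code* for $[U]$.

*Proof.* For fixed $t$, the condition on the right is $G$-invariant. By Theorem 3.3(a), it therefore suffices to treat one set $X=\{z_\alpha:\alpha<\lambda\}\Subset U$. We find relations $R_\chi,P_\chi$ such that the condition holds on $X$ and implies membership in $[U]$.

Applying Theorem 3.3(b) twice gives sequences $(D_\beta)$ and $(D'_\xi)$, bounded in $U$, with
$$z_\alpha\in D_\beta\subseteq D'_\xi\qquad(\alpha<\beta<\xi).$$
Fix $\chi$. For definable $D\subseteq M^z$, put $\widehat D=\{m\text{ from }N:\chi(M,m)\cap D\ne\emptyset\}$. This is an external relation on $N$.

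By Fact 2.1, the sets $E_\alpha=\chi(z_\alpha,N)$ are all $\theta$-honest in $N$ for one $\theta$. Choose an ultrafilter $r_\alpha$ containing $\{w:F\subseteq\theta(N,w)\subseteq E_\alpha\}$ for every finite $F\subseteq E_\alpha$. The external set
$$Q_\beta=\{w\text{ from }N:\theta(N,w)\subseteq\widehat{D_\beta}\}$$
belongs to $r_\alpha$ for all $\alpha<\beta$.

Apply Lemma 3.1 to $Q_\beta$ and $\{r_\alpha:\alpha<\beta\}$. The relation it produces is specified by a formula and finitely many ordinals below $\beta$. By Fodor's lemma, the same relation $S(w,p)$ works for unboundedly many $\beta$. Define on $N$
$$R_\chi(m,p)\iff\exists w\,\bigl(S(w,p)\wedge\theta(m,w)\bigr).$$
This relation is external. For every $\alpha$ there are $\beta>\alpha$ and $p$ with $S(N,p)\in r_\alpha$ and $S(N,p)\subseteq Q_\beta$. For these,
$$E_\alpha\subseteq R_\chi(N,p)\subseteq\widehat{D_\beta}.\tag{1}$$

The sets $\{p:R_\chi(N,p)\subseteq\widehat{D'_\xi}\}$ are external, and for $\lambda$ many $\xi$ they are defined by instances of the same formula. Let $P_\chi$ be their limit along a uniform ultrafilter on those $\xi$. Every $p$ satisfying (1) belongs to $P_\chi$. Thus every $z_\alpha$ satisfies the required condition.

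Conversely, suppose $z$ satisfies the condition. For each $\chi$ there is $\xi_\chi$ with $\chi(z,N)\subseteq\widehat{D'_{\xi_\chi}}$. Choose a definable $D\subseteq U$ containing all the $D'_{\xi_\chi}$. Every formula of $\operatorname{tp}(z/N)$ is satisfied in $D$. By (S), this type is realized in $D$, so $z\in[U]$. ∎

**Lemma 4.2 (separation).** *If $V\Subset U$ and a $G$-orbit $O$ is disjoint from $U$, then some $G$-invariant external set contains $O$ and is disjoint from $V$.*

*Proof.* Each small $X\subseteq V$ lies in a definable set disjoint from $O$. By (S), some formula $\chi(z,m_X)$ in the type of $O$ over $N$ has no solution in $X$. By (P), we can use the same $\chi$ for all $X$. Take the limit of the sets $\chi(M,m_X)$ along an ultrafilter containing $\{X:v\in X\}$ for every $v\in V$. ∎

For a relation $V$ and a formula $\theta(z,w)$, put
$$V^\theta=\{w:\theta(M,w)\cap V\neq\emptyset\}.$$
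If $V$ is external, so is $V^\theta$. Also $(gV)^\theta=g(V^\theta)$.

**Lemma 4.3.** *Let $V$ be external, $\theta$ a formula, and $\mathcal X$ any family of relations. There is a finite $\mathcal L\subseteq\mathcal X$ such that for each finite $\mathcal L'\subseteq\mathcal X$ there is a finite $P\subseteq M^w$ with the following property.*

*If $g\in G_{\mathcal L}$ and $gV^\theta\cap P=V^\theta\cap P$, then $gV$ and $V$ meet the same $G_{\mathcal L'}$-invariant $\theta$-honest sets.*

*Proof.* Suppose not. A counterexample $\mathcal L'$ remains one when enlarged. So we obtain finite sets $\mathcal L_0\subseteq\mathcal L_1\subseteq\cdots$, with groups $K_i=G_{\mathcal L_i}$, such that for each $i$ and each finite $P$ there are $g\in K_i$ and a $K_{i+1}$-invariant $\theta$-honest set $E$ satisfying
$$gV^\theta\cap P=V^\theta\cap P,\qquad\text{exactly one of }gV,\ V\text{ meets }E.\tag{2}$$

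Fix $n$. By downward induction on $i\le n$, we find a set $P_i$ of size $n-i$ shattered by $\{hV^\theta:h\in K_i\}$. Put $P_n=\emptyset$.

Suppose $h_s\in K_{i+1}$ satisfies $h_sV^\theta\cap P_{i+1}=s$, for each $s\subseteq P_{i+1}$. Choose $g,E$ as in (2) for $P=\bigcup_sh_s^{-1}P_{i+1}$. Then also $h_sgV^\theta\cap P_{i+1}=s$. Since $h_sE=E$, exactly one of $h_sgV$ and $h_sV$ meets $E$.

By honesty, choose $\theta(M,w)\subseteq E$ meeting each of the finitely many sets $h_sgV,h_sV$ that meets $E$. For each $s$, exactly one of $h_sgV^\theta$ and $h_sV^\theta$ contains $w$. So $w\notin P_{i+1}$, and $P_i=P_{i+1}\cup\{w\}$ is shattered.

Write $V^\theta=\psi(M,d)$. On any finite set, each conjugate of $V^\theta$ agrees with an instance of $\psi$. As $n$ was arbitrary, this contradicts NIP. ∎

Call a family $\mathcal X$ of external relations an *algebra* if it contains all definable relations, is closed under first-order definability, and each $U\in\mathcal X$ is the union of a small family of members $V\in\mathcal X$ with $V\Subset U$. The definable relations form an algebra. By Theorem 3.3(c), so do all the external relations.

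**Proposition 4.4 (local character).** *Let $\mathcal X,\mathcal Y$ be algebras and $U\in\mathcal Y$. There are small families $\mathcal L\subseteq\mathcal X$ and $\mathcal F\subseteq\mathcal Y$ with the following property. For each $W\in\mathcal X$ of the same arity as $U$ there is a small $A\subseteq M$ such that*
$$[gU\cap W]=[U\cap W]$$
*whenever $g\in G_{\mathcal L}$ and $gF$ agrees with $F$ on tuples from $A$ for all $F\in\mathcal F$. In particular, this holds for all $g\in G_{\mathcal L}\cap G_A$.*

*Proof.* Write $U$ as a small union of sets $V_s\Subset U$ from $\mathcal Y$. Let $\mathcal F$ consist of all the $V_s^\theta$. Let $\mathcal L$ be the union of the finite sets given by Lemma 4.3 for all pairs $(V_s,\theta)$.

Write $W$ as a small union of sets $W_t\Subset W$ from $\mathcal X$. Let $A$ contain the coordinates of all the sets $P$ given by that lemma for $(V_s,\theta)$ and $\mathcal L'=\{W_t\}$.

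Let $g$ be as in the statement. If $Z$ is external and $G$-invariant, then $W_t\cap Z$ is $G_{\{W_t\}}$-invariant and is $\theta$-honest for some $\theta$. Hence
$$gV_s\cap W_t\cap Z=\emptyset\iff V_s\cap W_t\cap Z=\emptyset.\tag{3}$$

Suppose an orbit $O$ misses $U\cap W$. Since $V_s\cap W_t\Subset U\cap W$, Lemma 4.2 and (3) show that $O$ misses $gV_s\cap W_t$. This holds for all $s,t$, so $O$ misses $gU\cap W$. The converse follows in the same way from $gV_s\cap W_t\Subset gU\cap W$. ∎

## 5. A criterion for conjugacy

Let $\mathcal C$ be a small family of external relations.

* A *pattern* of $\mathcal C$ is a finite conjunction of formulas $R(\bar x)$ and $\neg R(\bar x)$ with $R\in\mathcal C$, or the relation it defines. Repeated variables, dummy variables and the empty conjunction are allowed.
* For a pattern $U(x,z)$ and a tuple $a$, put $U{\restriction}a=U\cap(\{a\}\times M^z)$.
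* $\mathcal C$ is *tight* if, whenever $U$ is a member of $\mathcal C$ or the complement of one, $U$ is a union of members $V\in\mathcal C$ with $V\Subset U$.

Let $\sigma:\mathcal C\to\mathcal C^*$ be an arity-preserving bijection between such families. It acts on patterns by substitution. A *$\sigma$-map* is a small partial map $g$ of $M$, elementary over $N$, such that $a\in R\iff ga\in\sigma R$ for all $R\in\mathcal C$ and all tuples $a$ from its domain. When $\sigma$ is the identity, we say *$\mathcal C$-map*.

We call $\sigma$ a *similarity* if:

1. $[\sigma U]=[U]$ for every pattern $U$;
2. if $U$ is a member of $\mathcal C$ or the complement of one, there are $V_t\in\mathcal C$ with
$$U=\bigcup_tV_t,\quad \sigma U=\bigcup_t\sigma V_t,\quad V_t\Subset U,\quad \sigma V_t\Subset\sigma U.$$

An element of $G$ induces a similarity on any tight family. Inverses of similarities are similarities, as are unions of small chains of similarities.

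A small set $A$ *controls* $(U,a)$ if it contains $a$ and $[U{\restriction}ga]=[U{\restriction}a]$ for every $\mathcal C$-map $g$ defined on $A$. We call $\mathcal C$ *determined* if it is tight and every pair $(U,a)$, with $U$ a pattern, is controlled by some small set.

A small set is *$\mathcal C$-complete* if it controls all pairs $(U,a)$ with $a$ from it. The empty set is complete, and so are unions of small chains of complete sets. If $\mathcal C$ is determined, closing off in $\omega$ steps shows that every small set lies in a complete one.

Unions of small chains of determined families are determined. A determined family also remains determined after *adding constants*, by which we mean adding a small number of singletons and their complements. Indeed, a new pattern has the form $\{v:(c,v)\in U\cap Q\}$, where $c$ is a tuple of the constants, $U$ is an old pattern, and $Q$ is defined by equalities and inequalities. A set controlling $(U,ca)$ controls the new pattern at $a$.

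**Theorem 5.1.** *Let $\sigma:\mathcal C\to\mathcal C^*$ be a similarity between determined families. Every $\sigma$-map with $\mathcal C$-complete domain extends to an element of $G$ inducing $\sigma$. In particular, $\sigma$ is induced by an element of $G$.*

*Proof.* Call a $\sigma$-map $g$ *full* if $[U{\restriction}a]=[\sigma U{\restriction}ga]$ for every pattern $U$ and every $a$ from its domain. The empty map is full.

*Step 1. A full map $g$ with domain $A$ extends to a $\sigma$-map on any small $B\supseteq A$.*

Consider all true statements $\ell$ of the form $b_\ell\in U_\ell$, where $b_\ell$ is a tuple from $B$ and $U_\ell$ is a member of $\mathcal C$ or the complement of one. For each, choose $V_\ell\in\mathcal C$ with $b_\ell\in V_\ell$ and $\sigma V_\ell\Subset\sigma U_\ell$.

Let $e$ consist of a finite subset of $B$ and finitely many statements $\ell$ about it. Apply fullness to the conjunction of the corresponding $V_\ell$. This gives a map $g_e$ on that finite set, elementary over $N$ and agreeing with $g$ on elements of $A$, such that $g_eb_\ell\in\sigma V_\ell$ for all $\ell$ in $e$.

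For fixed $\ell$, the tuples $g_eb_\ell$ with $\ell$ in $e$ form a small subset of $\sigma V_\ell$. They therefore lie in a definable set $D_\ell\subseteq\sigma U_\ell$. In variables $(x_b)_{b\in B}$, the set
$$\operatorname{tp}(B/N)\ \cup\ \{x_a=ga:a\in A\}\ \cup\ \{x_{b_\ell}\in D_\ell:\text{all }\ell\}$$
is finitely satisfiable, as witnessed by the maps $g_e$. A realization given by (S) is the required extension.

Applying this to the empty map, we see that every small set is the domain of some $\sigma$-map and of some $\sigma^{-1}$-map.

*Step 2. A $\sigma$-map $g$ with $\mathcal C$-complete domain $A$ is full.*

Let $a$ be from $A$ and $(ga,z)\in\sigma U$. Choose a $\sigma^{-1}$-map $h$ defined on $gA$ and $z$. Then $hg$ is a $\mathcal C$-map on $A$, so
$$(ga,z)\in[U{\restriction}hga]=[U{\restriction}a].$$
This proves $[\sigma U{\restriction}ga]\subseteq[U{\restriction}a]$.

For the reverse inclusion, choose a $\sigma^{-1}$-map $h$ whose domain is $\mathcal C^*$-complete and contains $gA$. The inclusion just proved, applied to $h$, gives
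$$[U{\restriction}a]=[U{\restriction}hga]\subseteq[\sigma U{\restriction}ga].$$

By the two steps, a full map extends to a full map defined at any prescribed element. Fullness is preserved by inverses and by unions of small chains. A back-and-forth of length $\lambda$ finishes the proof. ∎

Let $\mathcal X$ be an algebra. Say that $\mathcal C$ is *independent from $\mathcal X$ over $\mathcal L$* if, for every pattern $U$ of $\mathcal C$ and every $W\in\mathcal X$ of the same arity, there is a small $A$ such that
$$[gU\cap W]=[U\cap W]\qquad\text{for all }g\in G_{\mathcal L}\cap G_A.$$

**Lemma 5.2.** *Let $\mathcal C,\mathcal W$ be determined and $\mathcal L\subseteq\mathcal C\cap\mathcal W$.*

(a) *If $\mathcal W\subseteq\mathcal X$ and $\mathcal C$ is independent from $\mathcal X$ over $\mathcal L$, then $\mathcal C\cup\mathcal W$ is determined.*

(b) *Suppose $[gU\cap W]=[U\cap W]$ for all $g\in G_{\mathcal L}$ and all patterns $U$ of $\mathcal C$ and $W$ of $\mathcal W$ of the same arity. Let $\sigma$ and $\tau$ be similarities from $\mathcal C$ and $\mathcal W$ onto determined families. If they agree on $\mathcal L$, then $\sigma\cup\tau$ is a similarity.*

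*Proof.* The patterns of $\mathcal C\cup\mathcal W$ have the form $U\cap W$.

(a) The union is tight. Given $U\cap W$ and $a$, choose $A$ witnessing independence for $U$ and $W{\restriction}a$. Enlarge $A$ to contain $a$ and to be complete for both families.

By Theorem 5.1, a $(\mathcal C\cup\mathcal W)$-map $g$ on $A$ extends to some $g_1\in G_{\mathcal C}$ and to some $g_2\in G_{\mathcal W}$. Then $g_2^{-1}g_1\in G_{\mathcal L}\cap G_A$, and
$$[(U\cap W){\restriction}ga]=[g_1U\cap g_2(W{\restriction}a)]=[g_2^{-1}g_1U\cap(W{\restriction}a)]=[(U\cap W){\restriction}a].$$

(b) Let $g_1,g_2\in G$ induce $\sigma,\tau$. Then $g_2^{-1}g_1\in G_{\mathcal L}$, so
$$[\sigma U\cap\tau W]=[g_2^{-1}g_1U\cap W]=[U\cap W].$$
Apply this to $R\setminus R'$ and $R'\setminus R$, for $R\in\mathcal C$ and $R'\in\mathcal W$ of the same arity. It gives $R=R'\iff\sigma R=\tau R'$. Hence $\sigma\cup\tau$ is a bijection satisfying condition 1. It inherits condition 2 from $\sigma$ and $\tau$. ∎

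## 6. Matching two chains of algebras

Let $(\mathcal X_i)_{i<\delta}$ be an increasing sequence of algebras, with $\delta<\lambda$. Write $\mathcal X_{<k}=\bigcup_{i<k}\mathcal X_i$ and $\mathcal C_i=\mathcal C\cap\mathcal X_i$.

For $k\le\delta$, call a small family $\mathcal C$ *$k$-closed* if it is determined and, for each $i<k$, the family $\mathcal C_i$ is determined and $\mathcal C$ is independent from $\mathcal X_i$ over $\mathcal C_i$.

**Lemma 6.1.**

(a) *Being $k$-closed is preserved by unions of small chains and by adding constants.*

(b) *If $\mathcal C$ is $k$-closed and $i<k$, then $\mathcal C_i$ is $i$-closed. Every $i$-closed subfamily of $\mathcal X_i$ is $\delta$-closed.*

(c) *Every small subfamily of $\mathcal X_{<k}$ is contained in a $k$-closed subfamily of $\mathcal X_{<k}$.*

*Proof.* (a) Each pattern involves finitely many relations, and independence persists when its base is enlarged. This handles unions. When constants are added, the conjuncts involving them can be moved from $U$ to $W$ in the definition of independence.

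(b) Independence passes to subfamilies, and any family is independent from any algebra over itself.

(c) For $U\in\mathcal X_{<k}$, let $i$ be least with $U\in\mathcal X_i$. Associate with $U$ the following members of $\mathcal X_i$:

* a small family of sets $V\Subset U$ with union $U$;
* the family $\mathcal F$, and the singletons of parameters defining the members of $\mathcal L$, given by Proposition 4.4 with $\mathcal X$ the definable relations and $\mathcal Y=\mathcal X_i$;
* for each $j<i$, the family $\mathcal L\subseteq\mathcal X_j$ given by Proposition 4.4 with $\mathcal X=\mathcal X_j$ and $\mathcal Y=\mathcal X_i$.

Close the given family under these operations and under taking patterns. The result $\mathcal C$ is small. Both $\mathcal C$ and each $\mathcal C_i$ are closed under all these operations, so they are tight.

Given a pattern $U$ and a tuple $a$, take the set $A$ supplied by the second item for $W=\{a\}\times M^z$. Enlarge it to contain $a$ and the parameters of $\mathcal L$. A $\mathcal C$-map on $A$ fixes those parameters, so it extends to some $g\in G_{\mathcal L}$. Moreover $g^{-1}F$ agrees with $F$ on $A$ for every $F\in\mathcal F$. Thus
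$$[U{\restriction}ga]=[g^{-1}U\cap W]=[U\cap W]=[U{\restriction}a].$$
So $\mathcal C$ is determined. The same argument applies to each $\mathcal C_i$.

The independence condition for $U$ over $\mathcal C_j$ is trivial if $U\in\mathcal X_j$. Otherwise it follows from the third item. ∎

Now let $(\mathcal X_i^*)_{i<\delta}$ be a second increasing sequence of algebras. For families on the starred side, subscripts and closedness refer to this sequence. Consider the following reflection property.

**(R)** Suppose $\mathcal V\subseteq\mathcal X_i$ is $i$-closed, and $g\in G$ satisfies $g\mathcal X_j=\mathcal X_j^*$ for all $j<i$. Then there is a similarity $\tau$ from $\mathcal V$ onto an $i$-closed family $\mathcal V^*\subseteq\mathcal X_i^*$ such that $\mathcal V^*_j=g\mathcal V_j$ for $j<i$, and $\tau R=gR$ whenever $gR\in\mathcal X_i^*$. The same holds with the two sequences interchanged.

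**Proposition 6.2.** *If all the algebras have size $\lambda$ and (R) holds for every $i<\delta$, then some $g\in G$ satisfies $g\mathcal X_i=\mathcal X_i^*$ for all $i<\delta$.*

*Proof.* A *$k$-match* is a similarity $\sigma:\mathcal C\cup\mathcal W\to\mathcal C^*\cup\mathcal W^*$, with the four families specified, such that:

* $\mathcal C$ and $\mathcal W$ are $k$-closed, and $\mathcal C\cap\mathcal X_{<k}\subseteq\mathcal W\subseteq\mathcal X_{<k}$;
* the same holds on the starred side;
* $\sigma\mathcal C=\mathcal C^*$, and $\sigma\mathcal W_i=\mathcal W_i^*$ for all $i<k$.

We prove the following by induction on $k\le\delta$.

**Claim.** *Every $k$-match is induced by some $g\in G$ with $g\mathcal X_i=\mathcal X_i^*$ for all $i<k$.*

The proposition is the case of the empty $\delta$-match. For $k=0$, the claim is Theorem 5.1. Let $k>0$.

By Lemma 5.2(a), each $\mathcal C\cup\mathcal W_i$ is determined. Hence so is their union $\mathcal C\cup\mathcal W$, and likewise on the starred side. By Theorem 5.1, every $k$-match is therefore induced by some element of $G$.

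The main task is to extend a given $k$-match $\sigma$ to one whose domain contains a prescribed $R\in\mathcal X_{<k}$.

*Preparation.* Use Lemma 6.1 and independence $\omega$ times. We obtain a $k$-closed family $\mathcal V$ with $\mathcal W\cup\{R\}\subseteq\mathcal V\subseteq\mathcal X_{<k}$, and a small set $A$ whose constants belong to $\mathcal V$, with this property. For $\mathcal E\in\{\mathcal C,\mathcal W\}$ and $i<k$,
$$[gU\cap W]=[U\cap W]\quad\text{for patterns $U$ of $\mathcal E$ and $W$ of $\mathcal V_i$},\tag{4}$$
whenever $g\in G_{\mathcal E_i}\cap G_A$.

Let $g_0\in G$ induce $\sigma$. Add the constants of $A$ to $\mathcal C$ and $\mathcal W$, add those of $g_0A$ to $\mathcal C^*$ and $\mathcal W^*$, and extend $\sigma$ by $g_0$. The result is still a $k$-match. Now (4) holds for all $g\in G_{\mathcal E_i}$, since conjuncts involving the new constants can be moved into $W$.

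*Transferring $\mathcal V$.* By induction on $i<k$, we construct increasing similarities $\tau_i$ with domain $\mathcal V_i$ such that:

* $\tau_i$ extends $\sigma|\mathcal W_i$;
* its range is an $i$-closed subfamily of $\mathcal X_i^*$;
* $\operatorname{ran}\tau_i\cap\mathcal X_j^*=\operatorname{ran}\tau_j$ for $j<i$.

Suppose $\tau_j$ has been constructed for all $j<i$. By (4) and Lemma 5.2(b), with $\mathcal L=\mathcal W_j$, each $(\sigma|\mathcal W_i)\cup\tau_j$ is a similarity. Hence so is
$$\rho=(\sigma|\mathcal W_i)\cup\bigcup_{j<i}\tau_j.$$
By Lemma 6.1(a,b), $\rho$ is an $i$-match, with $\mathcal W_i$ in the role of $\mathcal C$ and $\bigcup_{j<i}\mathcal V_j$ in the role of $\mathcal W$.

The claim for $i$ gives $g\in G$ inducing $\rho$, with $g\mathcal X_j=\mathcal X_j^*$ for $j<i$. Apply (R) to $\mathcal V_i$ and $g$ to obtain $\tau_i$. It extends $\rho$, because $\operatorname{ran}\rho\subseteq\mathcal X_i^*$. The other requirements are part of (R).

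Put $\tau=\bigcup_{i<k}\tau_i$. Its range is $k$-closed by Lemma 6.1(a,b). By (4) and Lemma 5.2(b), with $\mathcal L=\mathcal C_i$, each $(\sigma|\mathcal C)\cup\tau_i$ is a similarity. So $(\sigma|\mathcal C)\cup\tau$ is a $k$-match on $\mathcal C\cup\mathcal V$ extending $\sigma$, as required.

*Back-and-forth.* By symmetry, we can also add any member of $\mathcal X^*_{<k}$ to the range. Unions of small chains of $k$-matches are $k$-matches. In $\lambda$ steps we obtain a bijection $\bar\sigma\supseteq\sigma$ that maps $\mathcal X_i$ onto $\mathcal X_i^*$ for every $i<k$.

Every small part of $\bar\sigma$ is induced by an element of $G$, and its domain and range contain all singletons. Thus $\bar\sigma\{a\}=\{ga\}$ defines an element $g\in G$ inducing $\bar\sigma$. ∎

## 7. Proof of Theorem A

Let $(M_i)_{i<\gamma}$ and $(M_i^*)_{i<\gamma}$ be generic chains, with $\gamma>0$. Choose small models $N_0\prec M_0$ and $N_0^*\prec M_0^*$ and an isomorphism $f_0$ between them. For $0<j\le\gamma$, put $N_j=\bigcup_{i<j}M_i$ and $N_j^*=\bigcup_{i<j}M_i^*$.

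We construct increasing isomorphisms $f_j:N_j\to N_j^*$ satisfying:

**(†)** For $j\le k<\gamma$, $f_j$ maps the set of types over $N_j$ realized in $M_k$ onto the set of types over $N_j^*$ realized in $M_k^*$.

Then $f_\gamma$ is the required isomorphism of chains.

Each verification below concerns only the initial segments through one level $k$, and is invariant under isomorphism. For that verification we may assume these segments are standard, given by models $H_i$ and $H_i^*$.

For $j\le k$ we have $N_j\in H_k$. Elementarity and the saturation of $\mathbb M$ then give two facts:

* A type over $N_j$ is realized in $M_k$ if and only if it belongs to $H_k$.
* An external relation on $N_j$ is defined with parameters from $M_k$ if and only if it belongs to $H_k$.

**Initial and limit steps.** All types over $N_0$ are realized in $M_0$, and similarly on the starred side. So $f_0$ satisfies (†).

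At a limit $j$, take the union. If $p\in S(N_j)$ is realized in $M_k$, then $f_i(p|N_i)\in H_k^*$ for all $i<j$. Closure under short sequences gives $f_j(p)\in H_k^*$. The converse is symmetric.

**Successor step.** Put $N=N_j$ and $M=M_j$. Every set of formulas considered in (S) belongs to $H_j$, after renaming variables. So (S) holds for $(N,M)$, and likewise for $(N_j^*,M_j^*)$.

By (S) and (†) with $k=j$, a back-and-forth extends $f_j$ to an isomorphism $h:M\to M_j^*$. We use $h$ to identify these models. For $j<k<\gamma$, let
$$\mathcal X_k=\{\varphi(M,d):\varphi\text{ a formula},\ d\text{ from }M_k\},$$
and define $\mathcal X_k^*$ similarly. These families have size $\lambda$. They are algebras, by Fact 2.2, Theorem 3.3(c) and elementarity. We apply §6 to them, indexed by the interval $j<k<\gamma$.

To check (R) at level $k$, let $\mathcal V=\{R_\xi:\xi<\mu\}\subseteq\mathcal X_k$, enumerated without repetition, and $g$ be as in its hypothesis.

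Each pattern $U$ of $\mathcal V$ belongs to $H_k$. By Lemma 4.1 and elementarity, $[U]$ has a code in $H_k$. This code consists of a small number of relations on $N$ defined over $M_k$. By (†), their images under $f_j$ are defined over $M_k^*$. So the transported code belongs to $H_k^*$. Consequently **the set $[U]$, transported to $M_j^*$, belongs to $H_k^*$**.

Consider the following conditions on a sequence $(R_\xi^*)_{\xi<\mu}$ of distinct external relations on $M_j^*$, of the same arities as the $R_\xi$.

1. For every pattern $U$ of $\mathcal V$, the corresponding pattern $U^*$ satisfies $[U^*]=[U]$.
2. The same instances of $\Subset$ hold among the $R_\xi^*$ and their complements as among the $R_\xi$ and their complements.
3. The family $\{R_\xi^*:\xi<\mu\}$ is $k$-closed with respect to $(\mathcal X_l^*)_{j<l<k}$.
4. $R_\xi^*\in\mathcal X_l^*$ if and only if $R_\xi\in\mathcal X_l$, for $j<l<k$.
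5. $R_\xi^*=gR_\xi$ whenever $gR_\xi\in\mathcal X_k^*$.

The sequence $(gR_\xi)_{\xi<\mu}$ satisfies these conditions. They can be expressed with parameters in $H_k^*$: the earlier starred models and algebras, the sets $[U]$, small tables of indices, and a small sequence of members of $\mathcal X_k^*$.

By elementarity there is a solution in $H_k^*$. Its terms belong to $\mathcal X_k^*$. The map $R_\xi\mapsto R_\xi^*$ is a similarity, by conditions 1 and 2 and the tightness of both families. This proves one direction of (R), and the other is symmetric.

Proposition 6.2 now gives $g\in G$ with $g\mathcal X_k=\mathcal X_k^*$ for all $j<k<\gamma$. Put $f_{j+1}=g\circ h$, which extends $f_j$.

A type $\operatorname{tp}(d/M)$ is determined by the small family of relations $\varphi(M,d)$. It is therefore realized in $M_k$ exactly when all these relations belong to $\mathcal X_k$. Hence $f_{j+1}$ satisfies (†). ∎

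## 8. Proofs of Theorems B and C

**Proof of Theorem B.** Let $T$ be dependent and $\mathbb M=\bigcup_{\alpha<\lambda^+}M_\alpha$. Choose a continuous increasing chain $(K_\alpha)_{\alpha<\lambda^+}$ of elementary submodels of $H(\Omega)$ of size $\lambda$, containing $\lambda\cup\{\lambda,\mathbb M\}$. Arrange that $K_\alpha\in K_{\alpha+1}$ and that each $K_{\alpha+1}$ is closed under sequences of length $<\lambda$.

The union of this chain contains every element of $\mathbb M$. So there is a club $E$ of limit ordinals $\delta$ with $M_\delta=\mathbb M\cap K_\delta$.

Let $\delta_0<\dots<\delta_n$ be in $E$. Associate a block of models with each $\delta_m$.

* If $\operatorname{cf}\delta_m=\lambda$, use the single model $K_{\delta_m}$. It is closed under short sequences.
* If $\operatorname{cf}\delta_m=\kappa<\lambda$, use $(K_{\alpha_i})_{i<\kappa}$, where the $\alpha_i$ are increasing successor ordinals, cofinal in $\delta_m$ and above the earlier $\delta$'s.

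Concatenating the blocks gives a standard chain, and $M_{\delta_m}$ is the union of its $m$-th block. The lengths of the blocks depend only on the cofinalities. Theorem A gives the first assertion.

The cases $n=0$ and $n=1$ give (1)⇒(2) and (1)⇒(4). The implication (2)⇒(3) is trivial. If $T$ is independent, (3) and (4) fail by Shelah's theorems [Sh906, Theorems 2.8 and 2.9] stated in §1. ∎

**Proof of Theorem C(1).** By [Sh877, §0], a model $M$ is an *invariantly medium $(\lambda,\kappa)$-limit* if there is a nonempty, isomorphism-closed class $\mathbf F$ of continuous elementary chains $(M_i)_{i\le\alpha}$, $\alpha\le\kappa$, of models of size $\lambda$, such that:

* if a chain in $\mathbf F$ has $\alpha<\kappa$, and $M_\alpha\prec M'$ with $|M'|=\lambda$, then the chain extends within $\mathbf F$ by some $M_{\alpha+1}\succ M'$;
* a continuous chain with $\alpha$ a limit belongs to $\mathbf F$ if and only if all its segments $(M_i)_{i\le j}$, $j<\alpha$, do;
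* every chain in $\mathbf F$ with $\alpha=\kappa$ has $M_\kappa\cong M$.

Let $\mathbf F$ consist of the continuous chains whose terms of zero or successor index form a generic chain. The second condition follows from the definition of generic. The third follows from Theorem A, with $M$ the union of any generic chain of length $\kappa$.

For the first condition, Theorem A lets us assume that the given generic chain is standard. Embed $M'$ into $\mathbb M$ over $M_\alpha$. Then choose the next model $H$ to contain this image and all the previous $H_i$. ∎

**Proof of Theorem C(2).** Let $M$ be saturated of size $\lambda$ and let $N\prec M$ be small. Then (S) holds. A type $\operatorname{tp}(d/M)$, where $d$ has length $<\lambda$, is specified by a small family of relations $\varphi(M,d)$. By Lemma 6.1(c), applied to the algebra of all external relations, this family lies in a determined family $\mathcal C$.

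Enumerate $\mathcal C$ and record:

* the arities of its members;
* the instances of $\Subset$ among its members and their complements;
* a code for $[U]$, for each pattern $U$;
* the index of $\varphi(M,d)$, for each $\varphi$.

Since $2^{|N|}\le\lambda=\lambda^{<\lambda}$, there are at most $\lambda$ possible records. Equal records give a similarity. By Theorem 5.1, the corresponding types are conjugate. ∎
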